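\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bs}{\backslash}
\newcommand{\Mp}{\widetilde{\operatorname{Sp}}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\FJ}{\operatorname{FJ}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lim}{\operatorname{Lim}}
\newcommand{\Cusp}{\operatorname{Cusp}_{\psi_{\tilde N}}\tilde G}
\newcommand{\pn}{\psi_{\tilde N}}
\newcommand{\stint}{\int^{st}}
\newcommand{\whit}{\mathcal{W}}
\newcommand{\des}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eisen}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
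\newcommand{\iii}{\mathrm{i}}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Whittaker--Fourier coefficients on $\Mp_n$]{Whittaker--Fourier coefficients on $\Mp_n$:
the strong local conjecture and the exceptional spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For cusp forms on the metaplectic group which are obtained by descent, Lapid and Mao reduced their conjecture on
Whittaker--Fourier coefficients to a local identity. We prove the strong form of their local conjecture: it holds for every generic
representation of metaplectic type, unitarizable or not, over every local field of characteristic zero.
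By degenerating the local identity we then obtain a formula for the exceptional generic representations,
which lie outside the scope of the global conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{LM1} Lapid and Mao conjectured an exact relation between the Whittaker--Fourier coefficient of a generic cusp form and its Petersson norm.
For the metaplectic group $\tilde G=\Mp_n$ of rank $n$ they reduced it in \cite{LM2} to a local identity, using the descent of
Ginzburg--Rallis--Soudry \cite{GRS2}. Their result has two limitations. Locally, the identity makes sense only for the so-called good representations.
Globally, the descent misses a family of generic cusp forms, for which they proposed no formula. Our aim is to remove both limitations.

We first recall the result of \cite{LM2}. Let $F$ be a number field, $N'$ the standard maximal unipotent subgroup of $G'=\Sp_n$, and $\pn$ a non-degenerate
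character of $N'(F)\bs N'(\A)$. Write $\whit^{\pn}$ for the Whittaker--Fourier coefficient and $(\cdot,\cdot)$ for the bilinear Petersson pairing, both
for the Tamagawa measures. Let $\Cusp$ be the set of irreducible constituents of the orthogonal complement, in the genuine cuspidal spectrum,
of the forms with zero Whittaker function. This complement is multiplicity free.
Let $\tilde\pi$ be a generic irreducible representation in the discrete spectrum and $\tilde\pi^\vee$ its complex conjugate.
For any sufficiently large finite set of places $S$, local uniqueness gives a constant $C^S(\tilde\pi)$ such that
\[
\whit^{\pn}(\varphi)\whit^{\pn^{-1}}(\varphi^\vee)=C^S(\tilde\pi)\stint_{N'(F_S)}(\tilde\pi(u)\varphi,\varphi^\vee)\pn(u)^{-1}\,du
\]
for all $\varphi\in\tilde\pi$, $\varphi^\vee\in\tilde\pi^\vee$ which are unramified outside $S$. The integral is regularized as in \cite[\S2]{LM1}.
Put $\Delta^S=\prod_{i=1}^n\zeta^S(2i)$.

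Call $\pi=\pi_1\boxplus\dots\boxplus\pi_k$ a \emph{symplectic sum} if the $\pi_i$ are distinct unitary cuspidal representations and each
$L^S(s,\pi_i,\wedge^2)$ has a pole at $s=1$. A symplectic sum $\pi$ on $\GL_{2n}$ with $L(\frac12,\pi)\ne0$ has a descent $\tilde\pi\in\Cusp$.
By \cite[Theorem 6.2]{LM2}, all the $\pi_v$ are good and
\begin{equation}\label{eq: LM}
C^S(\tilde\pi)=2^{-k}\Delta^S\frac{L^S(\frac12,\pi)}{L^S(1,\pi,\sym^2)}\prod_{v\in S}c_{\pi_v}^{-1}.
\end{equation}
(Goodness and the constants $c_{\pi_v}$ are recalled in \S\ref{sec: integrals}.) Our first result is \cite[Conjecture 6.8]{LM2}, the stronger of the two
local conjectures made there.

\begin{theorem}\label{thm: local}
Over any local field of characteristic $0$, let $\pi$ be an irreducible generic representation of $\GL_{2n}$ of metaplectic type,
that is, distinguished by $\GL_n\times\GL_n$. Then $\pi$ is good and $c_\pi=\epsilon(\frac12,\pi,\psi)$.
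\end{theorem}

In particular the last product in \eqref{eq: LM} is $1$, as predicted by \cite[Conjecture 1.3]{LM1}.

The members of $\Cusp$ which are not descents are called \emph{exceptional}. They are those with a non-zero theta lift to $\SO(2n-1)$
\cite[Theorem 6.1]{LM2}, and they are non-tempered at almost all places. To describe them, consider \emph{pairs} $(\Sigma,T)$, where
$\Sigma=\Sigma_1\boxplus\dots\boxplus\Sigma_k$ is a symplectic sum on $\GL_{2n-2}$ and $T$ is a finite set of places with
$(-1)^{\abs T}=\epsilon(\frac12,\Sigma)$. Call the pair \emph{residual} if $T=\emptyset$ and $L(\frac12,\Sigma)\ne0$, and \emph{cuspidal} otherwise.

\begin{theorem}\label{thm: global}
\begin{enumerate}
\item The exceptional members of $\Cusp$ are in bijection with the cuspidal pairs. If $\tilde\pi$ corresponds to $(\Sigma,T)$, then its lift to $\GL_{2n}$ is
$\Sigma\boxplus\abs\cdot^{1/2}\boxplus\abs\cdot^{-1/2}$, and $T$ is the set of $v$ at which the central sign of $\tilde\pi_v$ differs from
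$\epsilon(\frac12,\Sigma_v)$.
\item For such $\tilde\pi$ and any sufficiently large $S$,
\begin{equation}\label{eq: main}
C^S(\tilde\pi)=\frac{2^{1-k-\abs S}\,\Delta^S}{\zeta^S(2)\,L^S(\frac32,\Sigma)\,L^S(1,\Sigma,\sym^2)}.
\end{equation}
\item Let $(\Sigma,\emptyset)$ be a residual pair and $\rho$ the descent of $\Sigma$ to $\Mp_{n-1}$. Then \eqref{eq: main} also holds for the
representation spanned by the residues at $\mu=\frac12$ of the Eisenstein series induced from $\abs\cdot^\mu\otimes\rho$.
\end{enumerate}
\end{theorem}

Thus $C^S$ is determined on the whole generic cuspidal spectrum. By a theorem of Gan--Ichino, part (3) accounts for the rest of the generic discrete spectrum
(Remark \ref{rem: all}). That remark is the only place where Arthur's classification enters.
Note that \eqref{eq: main} contains no central value, and that it has a factor $\frac12$ for each place of $S$.

The identity $c_\pi=\epsilon(\frac12,\pi,\psi)$ was proved for good unitarizable $\pi$ over $p$-adic fields in \cite{LM3}, and we use that result.
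Ichino--Lapid--Mao \cite{ILM} proved it for real discrete series, by means of formal degrees.
For unitary groups see Morimoto \cite{Mo}. Lapid--Mao--Morimoto \cite{LMM} recently treated symplectic and even orthogonal groups, assuming temperedness
at the archimedean places. There they integrate the local functional equation against the Plancherel density.
Our argument in the tempered case rests on the same idea, and the spectral limit in it is modelled on one of Beuzart-Plessis \cite{BP1}.
The use of a functional equation to continue zeta integrals in all the inducing parameters is suggested by \cite{BP2}.
For $n=1$ the exceptional forms are elementary theta functions and \eqref{eq: main} can be checked by hand; cf.\ \cite{Qi}.

The paper is arranged as follows. In \S\ref{sec: notation} we collect the local results that we need.
In \S\ref{sec: families} we locate the poles of the local integrals in families, using Bochner's tube theorem.
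Theorem \ref{thm: local} is proved in \S\ref{sec: descent}.
In \S\ref{sec: degenerate} we study the local identity at a point where the representation of $\GL_{2n}$ becomes reducible. This produces the factors $\frac12$.
In \S\ref{sec: exceptional} we construct the exceptional representations by descent from an Eisenstein series
which exists even when $L(\frac12,\Sigma)=0$, and prove parts (1) and (2) of Theorem \ref{thm: global}.
Part (3) is proved in \S\ref{sec: residual} by a separate computation.

\section{Notation and preliminaries}\label{sec: notation}

Until \S\ref{sec: exceptional}, $F$ is a local field of characteristic $0$ with a non-trivial character $\psi$.
We keep the conventions of \cite[\S2]{LM2}.

\begin{itemize}
\item $G=\Sp_{2n}\subset\GL_{4n}$, with Siegel parabolic subgroup $\GL_{2n}\ltimes U$ and maximal unipotent subgroup $N$.
We embed $G'$ in $G$ by $\eta(g)=\diag(I_n,g,I_n)$ and write $N=V\rtimes\eta(N')$.
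\item $K$, $K'$ are the standard maximal compact subgroups of $G$, $G'$. The modulus function of the Borel subgroup of $G'$ is $\delta_{B'}$.
We view $t=\diag(t_1,\dots,t_n)$ in the diagonal torus of $G'$ and put $t_{n+1}=1$.
\item $\psi_N(u)=\psi(u_{1,2}+\dots+u_{2n-1,2n})$ is a degenerate character of $N$, and
$\pn(u)=\psi(u_{1,2}+\dots+u_{n-1,n}-\frac12u_{n,n+1})$.
\item $\omega_\psi$ is the Weil representation of $V\rtimes\tilde G$ on $\mathcal S(F^n)$. For $\pn^{\mp1}$-generic representations, parabolic
induction, theta lifts and lifts to $\GL_{2n}$ are normalized by $\omega_{\psi^{\pm1}}$. So is the \emph{central sign} $z(\sigma)$: it is the ratio of the
scalars by which a preimage of $-I_{2n}$ acts on $\sigma$ and on the even Weil representation.
\item Haar measures come from the standard gauge forms and the self-dual measure on $F$.
\item $\tau[s]=\tau\otimes\abs\det^s$. We use the same letter for a representation of $\GL_m$ and its parameter.
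Local factors are Artin factors (see \cite{CST} for $\wedge^2$ and $\sym^2$), and $\psi$ is omitted from them.
The leading Taylor coefficient of $\gamma(s,\cdot)$ at $0$ is $\gamma^*(0,\cdot)$.
\item $\St$ is the generic irreducible quotient of $\abs\cdot^{-1/2}\times\abs\cdot^{1/2}$. For every $F$ it is tempered, its parameter is symplectic,
and $\epsilon(\frac12,\St)=-1$.
\end{itemize}
In the archimedean case we work with $K$-finite and $K'$-finite vectors. All the forms below are continuous (for the zeta integrals see \cite{Ka}),
so the resulting identities extend to smooth vectors.

\subsection{Local integrals}\label{sec: integrals}
Let $\tau_z=\tau_1[z_1]\times\dots\times\tau_l[z_l]$, $z\in\C^l$, be a representation of $\GL_{2n}$ with each $\tau_i$ unitary and square-integrable.
The Jacquet integral on $\GL_{2n}$ turns a section of $\Ind^G\tau_z$ into an $(N,\psi_N)$-equivariant function $W$ on $G$.
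Let $\I(\tau_z)$ be the span of the tensors $f=W\otimes\Phi$, $\Phi\in\mathcal S(F^n)$.
A family $f_z$ is \emph{holomorphic} if it comes from holomorphic sections. Put
\[
A(f)(g)=\int_{V\cap w^{-1}Nw\bs V}W(wv\eta(g))\,\omega_{\psi^{-1}}(vg)\Phi(0,\dots,0,1)\,dv,\qquad
w=\left(\begin{smallmatrix}&I_n&&\\&&&I_n\\-I_n&&&\\&&I_n&\end{smallmatrix}\right).
\]
For a $\pn^{-1}$-Whittaker function $\tilde W$ on $\tilde G$ put
\[
J(\tilde W,f)=\int_{N'\bs G'}\tilde W(g)A(f)(g)\,dg.
\]
Let $M:\I(\tau_z)\to\I(\tau_z^\vee)$ be the standard intertwining operator, given by integration over $U$ as in \cite[\S4]{LM2}.
Both $J$ and $M$ are defined by continuation from $\tau_z[s]$, $\Re s\gg0$. We quote the following from \cite[\S4]{LM2}.

\begin{itemize}
\item[(A1)] $A$ is a $\tilde G$-equivariant map to $\pn$-Whittaker functions. Its integral converges locally uniformly in $g$ and $z$.
Its value at $e$ is $1$ for unramified data with $W(e)=1$ (Lemmas 4.5, 4.9).
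\item[(A2)] If $\tau_z$ is irreducible and $\alpha<\frac12+\min\Re z_i$, then for all $m$
\[
\abs{A(f)(tk)}\ll\delta_{B'}(t)^{\frac12}\abs{\det t}^\alpha\prod_{i=1}^n(1+\abs{t_i/t_{i+1}})^{-m},\qquad k\in K'.
\]
This is locally uniform under the twists $\tau_z[s]$ (Lemmas 4.6, 4.11).
\item[(A3)] The poles of $M$ lie on hyperplanes. If $\tau_{z_0}=\pi[\frac12]$ with $\pi$ irreducible and self-dual, then every co-rank one factor of $M$
is holomorphic at $z_0$ (proof of Proposition 4.1).
\item[(A4)] $A$ does not vanish identically when $W$ ranges over a non-zero $G$-invariant space (\cite[\S1.3]{GRS1} and Remark 4.13).
The proof uses only the $(N,\psi_N)$-equivariance and, if $F$ is archimedean, the uniform moderate growth of $W$.
\end{itemize}

For $\pi$ as in Theorem \ref{thm: local}, the explicit descent is $\des_\psi(\pi)=A(M\I(\pi[\frac12]))$. It is non-zero by (A4).
One calls $\pi$ \emph{good} if for all $\psi$ the space $\des_\psi(\pi)$ is irreducible, and for $\tilde W\in\des_{\psi^{-1}}(\pi)$ the form
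$J(\tilde W,\cdot)$ on $\I(\pi[s])$ is holomorphic at $s=\frac12$ and factors there through $A\circ M$. Then $c_\pi$ is defined by
\begin{equation}\label{eq: c}
\stint_{N'}J(\tilde W(\cdot\,u),f)\pn(u)\,du=c_\pi\tilde W(e)A(Mf)(e),\qquad f\in\I(\pi[\tfrac12]).
\end{equation}
The parameter of such a $\pi$ is symplectic \cite[Theorem 1.1]{ALMSY}, and this is all that we will use.

\subsection{Generic representations of $\tilde G$}
The $\pn^{-1}$-generic square-integrable representations $\sigma_0$ of $\Mp_m$ correspond bijectively to the $2m$-dimensional sums $\phi_0$ of distinct
irreducible symplectic parameters. The bijection preserves twisted $\gamma$-factors, and replacing $\psi$ by $\psi^{-1}$ replaces $\sigma_0$ by $\sigma_0^\vee$.
In the $p$-adic case this is \cite[\S3]{ILM}. For $F=\R$, $\sigma_0$ is determined by its infinitesimal character $(a_i)$, $a_i\in\frac12+\mathbb Z_{\ge0}$, and
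$\phi_0$ is the sum of the parameters induced from $(z/\bar z)^{a_i}$. The $\gamma$-factors are compared by embedding $\sigma_0$ in a principal series.
For $F=\C$ we have $m=0$.

A \emph{datum} consists of $\phi_0$ and unitary square-integrable representations $\delta_1,\dots,\delta_r$ of general linear groups, of total rank $n$.
For $\mu\in\C^r$ put
\[
X_\mu=\delta_1[\mu_1]\times\dots\times\delta_r[\mu_r]\rtimes\sigma_0,\qquad
\phi_\mu=\phi_0\oplus\bigoplus_i(\delta_i[\mu_i]\oplus\delta_i^\vee[-\mu_i]).
\]
Every symplectic parameter is of the form $\phi_\mu$ with $\mu$ \emph{dominant}, that is, $\Re\mu_1\ge\dots\ge\Re\mu_r\ge0$.
The representation $X=X_\mu$ has exactly one $\pn^{-1}$-generic constituent. Jacquet integrals give non-zero Whittaker functionals $\Omega$ on $X$ (for $\pn^{-1}$) and
$\Omega^\vee$ on $X^\vee$ (for $\pn$), entire in $\mu$. They can be normalized so that
\begin{equation}\label{eq: jacquet}
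\stint_{N'}\langle X(u)v,v^\vee\rangle\pn(u)\,du=\Omega(v)\Omega^\vee(v^\vee).
\end{equation}
See \cite[\S2]{LM1}. In the archimedean case this formula, applied to Langlands data, is the definition of the left-hand side.
Write $\tilde W_v(g)=\Omega(X(g)v)$. Kaplan's functional equation (\cite{Ka}, \cite[\S4.4]{LM2}) and the multiplicativity of his $\gamma$-factors give,
for irreducible $\tau=\tau_z$ and imaginary $\mu$,
\begin{equation}\label{eq: FE}
J(\tilde W_v,Mf)=\omega_\tau((-1)^n2)\frac{\gamma(\frac12,\phi_\mu\otimes\tau)}{\gamma(0,\tau)\gamma(0,\wedge^2\tau)}J(\tilde W_v,f).
\end{equation}

By \cite{Sz} and \cite{Ka}, up to nowhere vanishing entire factors, the local coefficients of $X_\mu$ are products of the co-rank one factors
\begin{equation}\label{eq: loccoef}
\gamma(\mu_i-\mu_j,\delta_i\otimes\delta_j^\vee),\quad\gamma(\mu_i+\mu_j,\delta_i\otimes\delta_j),\quad
\frac{\gamma(\mu_i,\delta_i\otimes\phi_0)\gamma(2\mu_i,\sym^2\delta_i)}{\gamma(\mu_i+\frac12,\delta_i)}.
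\end{equation}

\begin{lemma}\label{lem: quotient}
Let $\mu$ be dominant. Assume either that $L(1,\sym^2\phi_\mu)\ne\infty$, or that $\delta_1[\mu_1]$ is the character $\abs\cdot^{1/2}$ and
$\Re\mu_i<\frac12$ for $i>1$. Then the functions $\tilde W_v$ form an irreducible representation $\sigma_\mu$, which is a Langlands quotient of $X_\mu$.
\end{lemma}

\begin{proof}
Consider the intertwining operator which inverts the roots that are positive on $\Re\mu$. It converges, and its image is the direct sum of the Langlands quotients.
Under either assumption the corresponding factors \eqref{eq: loccoef} are finite. (In the second case the poles of $\gamma(2\mu_1,1)$ and
$\gamma(\mu_1+\frac12,1)$ cancel.) Hence $\Omega$ factors through the image, which has only one generic summand.
\end{proof}

\begin{lemma}\label{lem: sign}
We have $z(X_\mu)=\epsilon(\frac12,\phi_\mu)$.
\end{lemma}

\begin{proof}
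Each $\delta_i$ contributes $\omega_{\delta_i}(-1)$ to both sides, so we may assume that $r=0$. The $p$-adic case is proved in \cite{LM3}; see also \cite{GS}.
Let $F=\R$. On the generic discrete series and their limits, the lowest $K'$-type differs from the Harish-Chandra parameter by a constant, while
$\epsilon(\frac12,\phi_0)=\prod(-1)^{a_i+1/2}$. So the ratio of the two sides is constant on these representations.
One of the limits occurs in $\St\times\dots\times\St\rtimes\sigma_0'$, where $\sigma'_0$ is either of rank $0$ or the odd Weil representation of $\Mp_1$,
whose parameter is $\St$. There the ratio is $1$.
\end{proof}

\subsection{The Plancherel formula}
Let $\mathcal X$ be the set of all $X=X_{\iii y}$, $y\in\R^r$, for all data, modulo the Weyl group. Write $\phi_X$ for the parameter of $X$.
For a genuine bi-$K'$-finite $h\in C_c^\infty(\tilde G)$ put $\check h(g)=h(g^{-1})$ and
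\[
W_h(g)=\int_{N'}h(ug)\pn(u)\,du,\qquad W_{h,X}(g)=\sum_i\Omega(X(g)X(\check h)e_i)\Omega^\vee(e_i^\vee),
\]
where $e_i$, $e_i^\vee$ are dual bases adapted to $K'$-types. Only finitely many data have $W_{h,X}\not\equiv0$.

\begin{proposition}\label{prop: planch}
Let $\nu$ be the Plancherel measure of $\tilde G$ on $\mathcal X$.
\begin{enumerate}
\item $W_h=\int_{\mathcal X}W_{h,X}\,d\nu(X)$. Moreover, for some $d$ and all $m$,
\[
\abs{W_{h,X}(tk)}\ll(1+\norm y)^{-m}\delta_{B'}(t)^{\frac12}\big(1+\textstyle\sum_i\abs{\log\abs{t_i}}\big)^d.
\]
\item For each datum, $d\nu$ is a constant multiple of $\abs{\gamma(0,Y_X)}\,dy$, where $Y_X$ is the complement of
$\sym^2\phi_0\oplus\bigoplus_i\delta_i\otimes\delta_i^\vee$ in $\sym^2\phi_X$.
\item Let $k_0$ be the length of $\phi_0$. Near a point where $\phi_X$ is multiplicity free,
\[
d\nu=\kappa\abs2^{-n}2^{-k_0}\gamma^*(0,\sym^2\phi_X)\frac{dy}{(2\pi)^r}.
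\]
Here $\kappa>0$ depends only on the datum, and $\kappa=1$ if $F$ is archimedean.
\end{enumerate}
\end{proposition}

\begin{proof}
For linear groups (1) is \cite[\S\S2.13--2.14]{BP1}. There the integral against $\pn$ is extended continuously to tempered functions and applied to
Harish-Chandra's Plancherel formula. That formula holds for $\tilde G$ \cite{HC,Li}. The extension uses only conjugation by the diagonal torus and
majorization by the function $\Xi$ of $G'$, so it applies to genuine functions. On matrix coefficients of $X$ it is proportional to
\eqref{eq: jacquet}, by uniqueness. The two agree, since for sections supported in the open cell both are given by the convergent integral.

By Harish-Chandra, $\nu$ is the Plancherel measure of the Levi subgroup divided by the scalar $j(X)$ which is the composition of the two opposite
intertwining operators. On $\mathcal X$, $j^{-1}$ is the squared absolute value of the local coefficient. The denominators in \eqref{eq: loccoef}
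have absolute value $1$ there. This gives (2).

The sign of $\gamma^*(0,\sym^2\phi_X)$ is $\epsilon(\frac12,\sym^2\phi_X)$. It is $1$ by \cite{De}, since the complex symplectic group is simply connected.
So (3) holds with some $\kappa>0$. Suppose that $F$ is archimedean. The formal degree of the representation $\sigma_0$ of $\Mp_m$ is
$\abs2^{-m}2^{-k_0}\abs{\gamma(0,\sym^2\phi_0)}$ \cite[Appendix B]{ILM}. The Plancherel measure of $\GL_1$ or $\GL_2$ at $\delta[\iii y]$ is
$\abs{\gamma^*(0,\delta\otimes\delta^\vee)}\,dy/2\pi$ \cite[\S2]{HII}. It remains to see that $j(X)^{-1}=\abs2^{m-n}\abs{\gamma(0,Y_X)}$.
Embedding the inducing data in principal series reduces this to rank one. A short root contributes the usual product of two Tate factors.
Each of the $n-m$ long roots contributes $j(\chi\rtimes1)^{-1}$ for $\Mp_1$, and we claim that this is
$\abs2^{-1}\abs{\gamma(0,\chi^2)}^2$ for unitary $\chi$.
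Over $\C$ the claim is the identity $\abs{\gamma(0,\chi^2)}=2\abs{\gamma(0,\chi)}$ for the standard $\psi$.
Over $\R$, with $\chi^2=\abs\cdot^{2\mu}$, the intertwining operator acts on the vector of weight $\pm\frac12$ by
$\sqrt{2\pi}\,\Gamma(\mu)/\Gamma(\mu+\frac12)$ times a root of unity, while
$\abs{\gamma(2\mu,1)}^2=\pi^{-1}\abs{\Gamma(\mu+\frac12)/\Gamma(\mu)}^2$. The claim follows.
\end{proof}

\section{Local integrals in families}\label{sec: families}

Fix a datum and a family $\tau_z$. For holomorphic families $v_\mu\in X_\mu$ and $f_z\in\I(\tau_z)$ write $J(\mu,z)=J(\tilde W_{v_\mu},f_z)$.
Let $\norm\cdot$ be the maximum norm and
\[
D=\{(\mu,z):\min_i\Re z_i>\norm{\Re\mu}-\tfrac12\}.
\]

\begin{proposition}\label{prop: cont}
The function $J(\mu,z)$ is holomorphic on $D$ and meromorphic on $\C^r\times\C^l$.
The poles of $J(\mu,z)/L(\frac12,\phi_\mu\otimes\tau_z)$ lie on those polar hyperplanes of $M$ which do not meet $D$.
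\end{proposition}

\begin{proof}
Up to a root of unity and the factor $\abs{\det t}^{\frac12-n}$, the value $A(f)(tk)$ is an integral of $W(\diag(t,I_n)\bar uw\eta(k))$
against a bounded function, over $\bar u$ in a subgroup of the opposite of $U$ (see the proof of \cite[Lemma 4.6]{LM2}).
Twisting $\tau_z$ by $s$, $\Re s>0$, multiplies the integrand by a factor of absolute value at most
$\abs{\det t}^{\Re s}\max(1,\norm{\bar u})^{-\Re s}$.
The functions $W$ and $\tilde W_{v_\mu}$ have uniform moderate growth, locally uniformly in $(\mu,z)$. In particular $\tilde W_{v_\mu}(tk)$
decays rapidly as any $\abs{t_i/t_{i+1}}\to\infty$. Hence $J(\mu,z+s)$ is jointly holomorphic for $(\mu,z)$ in a bounded set and $\Re s\gg0$.

For almost all $(\mu,z)$ both $X_\mu$ and $\tau_z$ are irreducible. The usual estimate in terms of exponents (cf.~\cite[\S15.2]{Wa}) then bounds $\tilde W_{v_\mu}$ as in (A2),
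with any $\alpha<-\norm{\Re\mu}$. Together with (A2), this shows that $J(\mu,z+s)$ converges and is holomorphic in $s$ as long as $(\mu,z+s)\in D$.
By Hartogs's lemma \cite[Lemma 2.2.11]{Ho}, whose proof allows a null set of exceptions, $J$ is holomorphic on $D$.

Choose an entire function $p(z)$ whose divisor is the polar divisor of $M$ on the $K$-types involved. Then $p(z)Mf_z$ is a holomorphic family.
So $p(z)J(\tilde W_{v_\mu},Mf_z)$ is holomorphic on $D'=\{(\mu,z):(\mu,-z)\in D\}$.
The set $D\cap D'$ is a convex neighborhood of the imaginary subspace, and \eqref{eq: FE} holds on it by continuation.
Let $q(z)=L(1,\tau_z^\vee)^{-1}L(1,\wedge^2\tau_z^\vee)^{-1}$. By \eqref{eq: FE}, the function
\[
p(z)q(z)J(\mu,z)/L(\tfrac12,\phi_\mu\otimes\tau_z)
\]
extends holomorphically to the connected tube $D\cup D'$. The convex hull of this tube is the whole space.
By Bochner's theorem \cite[Theorem 2.5.10]{Ho} the function is entire.

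Since $J$ is holomorphic on $D$, no hyperplane which meets $D$ is polar. The zeros of $q$ lie on hyperplanes $z_i=c$ or $z_i+z_j=c$ with $\Re c>0$,
and all of these meet $D$. The proposition follows.
\end{proof}

\section{The local descent}\label{sec: descent}

Let $\pi$ be an irreducible generic representation of $\GL_{2n}$ with symplectic parameter $\phi=\phi_\mu$.
Genericity means that $L(1,\phi\otimes\phi)\ne\infty$. By (A3) and Proposition \ref{prop: cont}, $J$ is therefore holomorphic at $(X_\mu,\pi[\frac12])$.
For $f\in\I(\pi[\frac12])$ define $\lambda(f)\in X_\mu^\vee$ and a $\pn$-Whittaker function $B(f)$ by
\[
\langle v,\lambda(f)\rangle=J(\tilde W_v,f),\qquad B(f)(g)=\Omega^\vee(X_\mu^\vee(g)\lambda(f)).
\]

\begin{theorem}\label{thm: identity}
For all $f\in\I(\pi[\frac12])$ we have $A(Mf)=\epsilon(\frac12,\pi)B(f)$.
If $\mu$ is dominant then $\des_{\psi^{-1}}(\pi)=\sigma_\mu$ and $\des_\psi(\pi)=\sigma_\mu^\vee$.
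\end{theorem}

We prove this together with Theorem \ref{thm: local}. The main step is the following limit.

\begin{lemma}\label{lem: limit}
Let $X_0\in\mathcal X$ have a multiplicity free parameter $\phi$, and let $\kappa$ be the constant of its datum.
Let $\Psi(x,X)$ be continuous on $[0,\frac14]\times\mathcal X$, supported on finitely many data, and rapidly decreasing in $y$ uniformly in $x$. Then
\[
\lim_{x\to0^+}\int_{\mathcal X}\frac{\gamma(2x,\wedge^2\phi)}{\gamma(x,\phi_X\otimes\phi)}\Psi(x,X)\,d\nu(X)=\kappa\abs2^{-n}\Psi(0,X_0).
\]
\end{lemma}

\begin{proof}
For irreducible bounded parameters $\rho$, $\rho'$, the factor $\gamma(s,\rho\otimes\rho')$ is holomorphic for $0\le\Re s\le\frac12$.
It vanishes there only when $\rho[s]\simeq\rho'^\vee$, and then to order one. Away from its zeros, it and its inverse grow at most polynomially.
The constituents of $\phi$ form $k_0+r$ \emph{blocks}: $k_0$ symplectic constituents and $r$ dual pairs.
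Thus $\gamma(2x,\wedge^2\phi)\sim(2x)^{k_0+r}\gamma^*(0,\wedge^2\phi)$.

Consider any datum $(\delta_j';\phi_0')$. Cut its parameter space into finitely many pieces, according to which of the $\delta'_j[\iii y_j]$ lie in a fixed small
neighborhood of which constituent of $\phi$. On a given piece, let $I_b$ be the set of $j$ attached in this way to the block $b$.
After dualizing and translating, we may assume that the $\delta_j'$, $j\in I_b$, are all equal to one constituent in $b$, and that these $y_j$ are small.
Put $e_b=1$ if $b$ occurs in $\phi_0'$ and $e_b=0$ otherwise. By Proposition \ref{prop: planch}(2), the density of
$\abs{\gamma(x,\phi_X\otimes\phi)}^{-1}d\nu$ is at most a polynomial in $y$ times
\[
\prod_b\Big(x^{-e_b}\prod_{j\in I_b}\frac{y_j^{2e_b}}{x^2+y_j^2}\prod_{\substack{i,j\in I_b\\i<j}}(y_i-y_j)^2\Big).
\]
If $e_b=1$, the factor for $b$ is $O(x^{-1})$. If $e_b=0$ and $I_b\ne\emptyset$, we use
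$\prod_{i<j}(y_i-y_j)^2\ll\sum_i\prod_{j\ne i}y_j^2$, which is seen by taking $i$ with $\abs{y_i}$ minimal. The integral of the factor for $b$ is then again $O(x^{-1})$.
In the remaining case the factor is $1$.

Hence a piece contributes $O(x)$ unless every block has $e_b=1$ or $I_b\ne\emptyset$. As $\dim\phi_X=\dim\phi$, this leaves only a neighborhood of $X_0$.
There, in coordinates centered at $X_0$,
\[
\gamma(x,\phi_X\otimes\phi)=x^{k_0}\prod_{j=1}^r(x^2+y_j^2)\cdot u(x,y),\qquad u(0,0)=\gamma^*(0,\wedge^2\phi)\gamma^*(0,\sym^2\phi),
\]
with $u$ continuous and non-vanishing. Finally $2x/(x^2+y_j^2)$ tends to $2\pi$ times the Dirac measure. Proposition \ref{prop: planch}(3) now gives the result.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm: identity} and \ref{thm: local}]
We first show that
\begin{equation}\label{eq: kappa}
A(Mf)=\kappa\,\epsilon(\tfrac12,\pi)B(f).
\end{equation}
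Suppose that $\mu$ is imaginary and $\phi$ is multiplicity free. Let $f_x\in\I(\pi[\frac12-x])$ be the flat family through $f$, where $0<x\le\frac14$.
By (A2) and Proposition \ref{prop: planch}(1) we may interchange integrals to get
\[
\int_{G'}A(Mf_x)(g)h(g)\,dg=\int_{N'\bs G'}A(Mf_x)(g)W_h(g)\,dg=\int_{\mathcal X}J(W_{h,X},Mf_x)\,d\nu(X).
\]
Both $\phi_X\otimes\phi$ and $\wedge^2\phi$ are self-dual of determinant one, so their $\gamma$-factors satisfy $\gamma(s)\gamma(1-s)=1$.
By \eqref{eq: FE} the last integral is therefore
\[
\frac{\abs2^{n-2nx}}{\gamma(\frac12-x,\phi)}\int_{\mathcal X}\frac{\gamma(2x,\wedge^2\phi)}{\gamma(x,\phi_X\otimes\phi)}J(W_{h,X},f_x)\,d\nu(X).
\]
The same estimates show that Lemma \ref{lem: limit} applies to $\Psi(x,X)=J(W_{h,X},f_x)$. Letting $x\to0$ we obtain
\[
\int_{G'}A(Mf)h=\kappa\,\epsilon(\tfrac12,\pi)J(W_{h,X_\mu},f)=\kappa\,\epsilon(\tfrac12,\pi)\int_{G'}B(f)h.
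\]
As $h$ is arbitrary, \eqref{eq: kappa} follows in this case.

Now let $\mu$ vary, and let $f$ vary in a flat family. Both sides of \eqref{eq: kappa} are holomorphic on the set where $L(1,\phi_\mu\otimes\phi_\mu)\ne\infty$.
This set is the complement of a locally finite union of hyperplanes, so it is connected. The two sides agree on a dense subset of $\iii\R^r$.
Hence \eqref{eq: kappa} holds in general.

Take $\mu$ dominant. By Lemma \ref{lem: quotient}, $\lambda(f)$ lies in the irreducible subrepresentation $\sigma_\mu^\vee$ of $X_\mu^\vee$.
Since $\des_\psi(\pi)\ne0$, \eqref{eq: kappa} shows that $\des_\psi(\pi)$ is the Whittaker model of $\sigma_\mu^\vee$.
The same argument for $\psi^{-1}$ shows that $\des_{\psi^{-1}}(\pi)$ is the $\pn^{-1}$-generic constituent of
$\delta_1^\vee[-\mu_1]\times\dots\times\delta_r^\vee[-\mu_r]\rtimes\sigma_0$. This representation has the same constituents as $X_\mu$, so $\des_{\psi^{-1}}(\pi)=\sigma_\mu$.
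Moreover $B(f)$ determines $\lambda(f)$, so $J(\tilde W_v,f)$ factors through $A(Mf)$. Thus $\pi$ is good.

By \eqref{eq: jacquet} the left-hand side of \eqref{eq: c} is $\tilde W(e)B(f)(e)$. Hence $c_\pi=\kappa^{-1}\epsilon(\frac12,\pi)$.
In the archimedean case we know that $\kappa=1$. In the $p$-adic case, a tempered $\pi$ with the given datum is of metaplectic type \cite[Theorem 3.6]{LM2},
and we have just shown that it is good. By \cite[\S3]{LM3} it satisfies $c_\pi=\epsilon(\frac12,\pi)$. So again $\kappa=1$.
\end{proof}

\section{A degenerate local identity}\label{sec: degenerate}

Let $\Sigma$ be a unitarizable generic representation of $\GL_{2n-2}$ with symplectic parameter. Its exponents lie in $(-\frac12,\frac12)$.
Let $X'$ be the induced representation of $\Mp_{n-1}$ attached to $\Sigma$, in dominant form.
Put $X^+=\abs\cdot^{1/2}\rtimes X'$, and let $X^-$ be attached in the same way to $\Sigma\times\St$.
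Let $\sigma^\pm$ be the generic quotients of $X^\pm$ given by Lemma \ref{lem: quotient}. By Lemma \ref{lem: sign},
\[
z(\sigma^\pm)=\pm\epsilon(\tfrac12,\Sigma).
\]
(For $n=1$ these are the even and odd Weil representations.) Consider
\[
\tau(a,s,b)=\abs\cdot^a\times\Sigma[s]\times\abs\cdot^b,\qquad \Lim=\lim_{a\to0}\,\lim_{s\to\frac12}\,\lim_{b\to1}.
\]
The order of the limits matters.

\begin{proposition}\label{prop: degenerate}
Let $f=W\otimes\Phi$ be a holomorphic family in $\I(\tau(a,s,b))$. Then $\Lim MW$ exists, and so does $\Lim J(\tilde W_v,f)$ for $v\in X^\pm$.
Let $\lambda^\pm(f)\in(\sigma^\pm)^\vee$ be the functional given by the latter limit, and $B^\pm(f)$ its Whittaker function with respect to $\Omega^\vee$. Then
\begin{equation}\label{eq: degenerate}
\Lim A(Mf)=\tfrac12\big(z(\sigma^+)B^+(f)+z(\sigma^-)B^-(f)\big).
\end{equation}
Neither $B^+$ nor $B^-$ vanishes identically.
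\end{proposition}

\begin{proof}
Near $(0,\frac12,1)$ the only singularity of $M$ is a simple pole along $a=0$, since all the other co-rank one factors converge.
For $X^-$ this point lies in $D$, so $J$ is holomorphic there.
For the family $\abs\cdot^{\frac12+x}\rtimes X'$ with $x$ near $0$, Proposition \ref{prop: cont} shows that the only singularity of $J$ is at most a simple pole along $a=x$.
Indeed, this is the only pole of the $L$-factor, and the hyperplane $a=0$ meets $D$. So we may put $s=\frac12$. Write $b=1+y$ and
\[
A(Mf)=\frac{P(a,y)}a,\qquad J(\tilde W_{v_x},f)=\frac{Q(x,a,y)}{a-x},
\]
where $v_x$ is the flat family through $v\in X^+$, and $P$, $Q$ are holomorphic at the origin. Subscripts will denote partial derivatives at the origin.

\emph{The line $y=a$.} The intertwining operator from $\Sigma[\frac12]\times\abs\cdot^a$ to $\abs\cdot^a\times\Sigma[\frac12]$ and its local coefficient are
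holomorphic and invertible at $a=0$. So we may interchange these two factors without changing the notion of a holomorphic family.
On the line $y=a$ the Jacquet integral of $\abs\cdot^a\times\abs\cdot^{1+a}$ factors through $\St[\frac12+a]$. Hence $f$ is a holomorphic family in
$\I(\Sigma[\frac12]\times\St[\frac12+a])$. By (A3), $MW$ is holomorphic along this line. Therefore $aMW$ vanishes at the origin, and $MW$ has a limit along every line
through the origin other than $a=0$. In particular $\Lim A(Mf)=P_a$. Theorem \ref{thm: identity} for $\Sigma\times\St$ gives
\begin{equation}\label{eq: minus}
P_a+P_y=z(\sigma^-)B^-(f),
\end{equation}
and shows that $B^-\not\equiv0$.

For the family $\Sigma[\frac12]\times\St[\frac12+a]$ the point $x=a=0$ lies in $D$. So $J(\tilde W_{v_x},f)$ has no pole on the plane $y=a$, that is, $Q(a,a,a)=0$.
Thus $Q(0)=0$ and $Q_x+Q_a+Q_y=0$. In particular $\Lim J(\tilde W_v,f)=Q_a$.

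\emph{The line $x=y=-a$.} Here $\tau=\pi_a[\frac12]$, where $\pi_a=\abs\cdot^{a-\frac12}\times\Sigma\times\abs\cdot^{\frac12-a}$.
For small $a>0$, $\pi_a$ is irreducible and has the same parameter as $\abs\cdot^{\frac12+x}\rtimes X'$. Along this line $J$ tends to
\[
\tfrac12(-Q_x+Q_a-Q_y)=Q_a=\langle v,\lambda^+(f)\rangle.
\]
So Theorem \ref{thm: identity} for $\pi_a$ gives, in the limit,
\begin{equation}\label{eq: plus}
P_a-P_y=z(\sigma^+)B^+(f).
\end{equation}
The average of \eqref{eq: minus} and \eqref{eq: plus} is \eqref{eq: degenerate}.

Finally, the limit of $MW$ along the last line exists for every holomorphic section. Hence it depends only on the section at $a=0$, and it defines a $G$-equivariant map.
For a section supported in the open Bruhat cell, $MW(e)$ is an integral over a compact set, and we can make it non-zero at $a=0$.
So the map is non-zero. By (A4) and \eqref{eq: plus}, $B^+\not\equiv0$.
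\end{proof}

\section{Exceptional representations}\label{sec: exceptional}

From now on $F$ is a number field. For a symplectic sum $\Sigma$ on $\GL_{2n-2}$ put $\Pi=\Sigma\boxplus\abs\cdot^{1/2}\boxplus\abs\cdot^{-1/2}$.
We will use the following consequence of \cite[\S6]{LM2}, Theorem \ref{thm: identity} and Lemma \ref{lem: sign}:
\begin{equation}\label{eq: rho}
\begin{gathered}
\text{if $\rho$ is a generic cuspidal representation of $\Mp_{n-1}$ with lift $\Sigma$,}\\
\text{then $L(\tfrac12,\Sigma)\ne0$ and $z(\rho_v)=\epsilon(\tfrac12,\Sigma_v)$ for all $v$.}
\end{gathered}
\end{equation}
Indeed, $\rho$ is then isomorphic to the descent of $\Sigma$, whose local components are the local descents.

\subsection{Parameters}
Let $\tilde\pi\in\Cusp$ be exceptional. Its theta lift $\theta$ to the split group $\Orth(2n-1)$ is irreducible, cuspidal and generic,
and $\theta$ lifts back to $\tilde\pi$ (\cite[Ch.~11]{GRS2}, \cite{JS2}). The transfer of $\theta|_{\SO(2n-1)}$ is a symplectic sum $\Sigma$
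(\cite{CKPS}, \cite{GRS2}), and the lift of $\tilde\pi$ is $\Pi$. Define $T$ as in Theorem \ref{thm: global}.
The product of the central signs of an automorphic representation is $1$, so $(\Sigma,T)$ is a pair.

\begin{lemma}\label{lem: inj}
The pair $(\Sigma,T)$ is cuspidal, and it determines $\tilde\pi$.
\end{lemma}

\begin{proof}
By rigidity \cite{JS1}, $\Sigma$ determines the isomorphism class of $\theta|_{\SO(2n-1)}$.
In the Weil representation of the dual pair, $-1\in\Orth(2n-1)$ and the normalized central element of $\tilde G$ act by the same operator.
So $\theta_v(-1)=z(\tilde\pi_v)$, and $(\Sigma,T)$ determines the class of $\theta$. By Howe duality and multiplicity freeness it determines $\tilde\pi$.

Suppose that $L(\frac12,\Sigma)\ne0$. By \cite{Fu} the theta lift of $\theta|_{\SO(2n-1)}$ to $\Mp_{n-1}$ is non-zero and generic.
So some twist $\theta'$ of $\theta$ by a sign character lifts to a representation $\rho$ as in \eqref{eq: rho}, and $\theta'_v(-1)=\epsilon(\frac12,\Sigma_v)$.
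If $T=\emptyset$ then $\theta'=\theta$. By the tower property this contradicts the cuspidality of the lift of $\theta$ to $\Mp_n$.
\end{proof}

\subsection{An Eisenstein series}
Fix any symplectic sum $\Sigma$ on $\GL_{2n-2}$. We index roots by the blocks $e_a,e_1,\dots,e_k,e_b$ of
\begin{equation}\label{eq: inducing}
\abs\cdot^a\otimes\Sigma_1[s]\otimes\dots\otimes\Sigma_k[s]\otimes\abs\cdot^b.
\end{equation}
We need three facts about global co-rank one intertwining operators at $s=\frac12$.
\begin{itemize}
\item[(i)] The operator for the root $2e_i$ is $L^S(s,\Sigma_i)L^S(2s,\Sigma_i,\wedge^2)$ times a holomorphic operator, by (A3).
\item[(ii)] An operator which interchanges two inequivalent cuspidal blocks, with argument $0$, $2s$ or $s+1$, is holomorphic.
\item[(iii)] The operator from $\abs\cdot^{-1}\times\Sigma_i[-s]$ to $\Sigma_i[-s]\times\abs\cdot^{-1}$ is $L^S(1-s,\Sigma_i)^{-1}$ times a holomorphic operator.
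Indeed, its inverse is $L^S(1-s,\Sigma_i)/L^S(2-s,\Sigma_i)$ times local operators which are convergent and invertible at $s=\frac12$.
\end{itemize}

\begin{lemma}\label{lem: R}
The Eisenstein series on $\Sp_{2n-1}$ induced from $\Sigma_1[s]\otimes\dots\otimes\Sigma_k[s]$ and the trivial representation of $\Sp_1$ has a pole of order at most
$k$ at $s=\frac12$. The space $R$ of its coefficients of $(s-\frac12)^{-k}$ consists of square-integrable forms.
\end{lemma}

\begin{proof}
Its cuspidal components are obtained by applying intertwining operators to a section induced from
$\Sigma_1[s]\otimes\dots\otimes\Sigma_k[s]\otimes\abs\cdot^{-1}$, for Weyl elements which do not invert $2e_b$.
If such an element inverts $e_i+e_b$ then it inverts $2e_i$. So each factor of type (iii) is accompanied by the factor of type (i) with the same $i$,
and $L^S(s,\Sigma_i)/L^S(1-s,\Sigma_i)$ is holomorphic at $\frac12$.
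Hence the order of the pole is at most the number of inverted roots $2e_i$. In a term of order $k$, every block has exponent $-\frac12$ or $-1$.
The lemma follows from \cite[I.4.10--I.4.11]{MW}.
\end{proof}

For $\xi\in\Ind^{G(\A)}(1\otimes R)$ let $\eisen(\xi,a)$ be the Eisenstein series induced from $\abs\cdot^a\otimes R$, and $\MM(a)$ its intertwining operator.
By Lemma \ref{lem: R} both are holomorphic at $a=0$. With $\eisen(\xi)=\eisen(\xi,0)$ and $\MM=\MM(0)$ we have $\MM^2=1$ and $\eisen(\MM\xi)=\eisen(\xi)$.

Put $\Res=\Lim\,(s-\frac12)^k(b-1)$. The residue at $b=1$ of an Eisenstein series on $\Sp_1$ is constant.
So every flat section $\varsigma$ induced from \eqref{eq: inducing} gives a vector $\xi$ with $\eisen(\xi)=\Res E(\varsigma;a,s,b)$, and every $\xi$ arises in this way.

Let $\varsigma$ be factorizable and standard outside $S$, let $W_v$ be the Jacquet integrals of its components, and write $\tau=\tau(a,s,b)$.
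The Whittaker coefficient of the Eisenstein series on $\GL_{2n}$ built from $\varsigma$ is $w^S\prod_{v\in S}W_v$ on $G(F_S)$, where
\[
(w^S)^{-1}=L^S(1+a-s,\Sigma)L^S(1+s-b,\Sigma)\zeta^S(1+a-b)\prod_{i<j}L^S(1,\Sigma_i\times\Sigma_j).
\]
Define
\[
m^S=\Res\frac{w^SL^S(0,\tau)L^S(0,\tau,\wedge^2)}{L^S(1,\tau)L^S(1,\tau,\wedge^2)},\qquad
l^S=\Res\frac{w^SL^S(\frac12,\Pi\times\tau)}{\Delta^SL^S(1,\tau)L^S(1,\tau,\wedge^2)}.
\]
After the limits in $b$ and $s$, the first quotient is a non-zero constant times $\zeta^S(a+2)^{-1}L^S(a+\frac32,\Sigma)^{-1}$. So $m^S$ is finite and non-zero.
The ratio of the two quotients is
\[
\Delta^S\frac{\zeta^S(a+b)}{\zeta^S(a+1)}\cdot\frac{L^S(a+s,\Sigma)}{L^S(a+\frac12,\Sigma)}\cdot\frac{L^S(b+s,\Sigma)}{L^S(1+s,\Sigma)}\cdot
\frac{L^S(2s,\Sigma,\wedge^2)}{L^S(s+\frac12,\Sigma\times\Sigma)\,\zeta^S(b+1)L^S(b+\frac12,\Sigma)}.
\]
Therefore
\begin{equation}\label{eq: ratio}
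\frac{m^S}{l^S}=\frac{2^{-k}\Delta^S}{\zeta^S(2)L^S(\frac32,\Sigma)L^S(1,\Sigma,\sym^2)}.
\end{equation}

\begin{lemma}\label{lem: two}
The $\psi_N$-coefficient of $\eisen(\xi)$ is $\mathcal T(\xi)+\mathcal T(\MM\xi)$, where $\mathcal T$ is linear and, for $\varsigma$ as above,
\[
\mathcal T(\xi)=m^S\prod_{v\in S}\Lim MW_v\quad\text{on }G(F_S).
\]
If $\varsigma_{v_0}$ is supported in the open Bruhat cell, then $\mathcal T(\MM\xi)(g)=0$ whenever $g_{v_0}=e$.
\end{lemma}

\begin{proof}
The constant term of $E(\varsigma;a,s,b)$ along $U$ is a sum of Eisenstein series on $\GL_{2n}$, indexed by the set $I$ of blocks which are dualized.
The Weyl element for $I$ inverts the roots $2e_i$ and $e_i+e_j$ with $i,j\in I$, and the positive roots $e_i-e_j$ with $i\in I$, $j\notin I$.
The Whittaker coefficient on $\GL_{2n}$ contributes entire Jacquet integrals divided by partial $L$-functions, as in $w^S$.

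Let $a$ be generic. A term has a pole along $b=1$ only if $b\in I$. In that case the denominators include $L^S(1+s-b,\Sigma_i)$ exactly for the $i\in I$,
and at $b=1$ these cancel the factors $L^S(s,\Sigma_i)$ in (i). The other denominators do not vanish at $s=\frac12$.
By (i) and (ii), the term has a pole of order $k$ at $s=\frac12$ only if $I\supset\{1,\dots,k,b\}$.

So the $\psi_N$-coefficient of $\eisen(\xi,a)$ is a sum of two terms: $\mathcal T(\xi,a)$, for which $a\in I$, and $\mathcal T'(\xi,a)$, for which $a\notin I$.
The center of $\GL_{2n}$ acts on them by different characters. Hence the functional equation $\eisen(\xi,a)=\eisen(\MM(a)\xi,-a)$ gives
$\mathcal T'(\xi,a)=\mathcal T(\MM(a)\xi,-a)$. The first term comes from the long intertwining operator $M$. By the factorization in \cite[\S6.4]{LM2} and
Proposition \ref{prop: degenerate}, it is holomorphic at $a=0$, with the stated value.
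For $g_{v_0}=e$, the factor at $v_0$ of the term with $a\notin I$ is the continuation of an integral of $\varsigma_{v_0}$ over a non-open cell. This gives the last assertion.
\end{proof}

\subsection{Its descent}
Let $\mathcal V$ be the span of the tensors $x=\xi\otimes\Phi$, $\Phi\in\mathcal S(\A^n)$, which are standard outside $S$. Put
\[
\FJ(x)(g)=\int_{V(F)\bs V(\A)}\eisen(\xi)(v\eta(g))\,\Theta_{\psi^{-1}}^\Phi(vg)\,dv,
\]
where $\Theta^\Phi_{\psi^{-1}}$ is the theta function. It is a function of uniform moderate growth on $G'(F)\bs\tilde G(\A)$.

Let $v\notin S$ and let $\chi_i^{\pm1}$, $i<n$, be the Satake parameters of $\Sigma_v$. Put $\chi_n=\abs\cdot^{1/2}$.
Since $\Ind(1\otimes R)$ is unitary, $\xi$ generates an irreducible unramified representation of $G(F_v)$.
Comparing Satake parameters, we see that it is a constituent of the representation induced from the character
$\bigotimes_{i=1}^n\chi_i\circ\det$ of $\GL_2^n$. By \cite[Theorem 6.4]{GRS2}, the Fourier--Jacobi modules of the latter of depth greater than $n$ vanish for all additive characters,
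and the one of depth $n$ is the principal series of $\tilde G$ attached to $\chi_1,\dots,\chi_n$. This has two consequences.

First, $\FJ(x)$ is a Hecke eigenfunction outside $S$, with the Satake parameters of $\Pi$.

Second, we have
\begin{equation}\label{eq: unfold}
\whit^{\pn}(\FJ(x),\cdot)=A\big(\whit^{\psi_N}(\eisen(\xi),\cdot)\otimes\Phi\big),
\end{equation}
where $A$ is now the adelic integral. This is \cite[Theorem 9.7(1)]{GRS2} in the form \cite[Theorem 6.3]{LM2}.
It is stated there for residues of Siegel Eisenstein series, but it uses only the vanishing of the Fourier--Jacobi coefficients of depth greater than $n$.
Indeed, its proof consists of root exchanges, which are valid for every automorphic form, and of Fourier expansions along the last $n$ long roots of $G$.
The non-constant terms of these expansions factor through those deeper coefficients.

Now fix a pair $(\Sigma,T)$ with $T\subset S$. Let $\sigma_v$ be $\sigma_v^-$ for $v\in T$ and $\sigma_v^+$ otherwise, and put $z_v=z(\sigma_v)$. Then $\prod_{v\in S}z_v=1$.
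The element $-I_{2n}\in G'(F_v)$ defines an involution $\iota_v$ of $\mathcal V$. It acts through $\eta$ on $\xi$ and by $\Phi_v\mapsto\Phi_v(-\,\cdot)$ on $\Phi$.
The maps $\FJ$ and $A$ carry $\iota_v$ to the central sign. Let $\mathcal V_T$ be the subspace on which $\iota_v=z_v$ for all $v\in S$. It is stable under $\MM$.

\begin{lemma}\label{lem: nonzero}
$\whit^{\pn}\circ\FJ$ does not vanish on $\mathcal V_T$.
\end{lemma}

\begin{proof}
Fix a finite place $v_0\in S$. At the other $v\in S$, choose data $f_v$ with $\iota_v=z_v$ and $\Lim A(Mf_v)(e)\ne0$. This is possible by Proposition \ref{prop: degenerate}.
Apply the local integrals $A(\cdot)(e)$ at all $v\ne v_0$ to the $\psi_N$-coefficient of $\eisen(\xi)$.
We get a $G(F_{v_0})$-equivariant map from sections $\varsigma_{v_0}$ to $(N,\psi_N)$-equivariant functions.
It is non-zero: for a suitable section supported in the open cell, the first term in Lemma \ref{lem: two} is non-zero at $e$ and the second vanishes.
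By (A4) and \eqref{eq: unfold}, $\whit^{\pn}(\FJ(x))\ne0$ for some data at $v_0$, which we may take to be an eigenvector of $\iota_{v_0}$.
As $\FJ(x)$ is automorphic, the product of its central signs is $1$. So the eigenvalue is $z_{v_0}$.
\end{proof}

We do not need to know that the descent is cuspidal. The following is enough.

\begin{lemma}\label{lem: cusp}
If $(\Sigma,T)$ is cuspidal and $x\in\mathcal V_T$, then $\varphi=\FJ(x)$ and its cuspidal projection have the same Whittaker function.
\end{lemma}

\begin{proof}
Let $h$ be a smooth genuine $(N'(\A),\pn^{-1})$-equivariant function, compactly supported modulo $N'(\A)$.
The Poincar\'e series $P_h=\sum_{\gamma\in N'(F)\bs G'(F)}h(\gamma\,\cdot)$ has compact support, and $(\varphi,P_h)$ is the integral of $h$ against the
Whittaker function of $\varphi$. For a large truncation parameter, $(\varphi,P_h)=(\Lambda\varphi,P_h)$, where $\Lambda$ is Arthur's truncation operator.
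The function $\Lambda\varphi$ is rapidly decreasing and has the same cuspidal projection as $\varphi$ \cite[I.2.13]{MW}.
Decompose it in $L^2$ as $\sum_\chi\varphi_\chi$ according to classes of cuspidal data \cite[II.2.4]{MW}.
Suppose that $(\varphi_\chi,P_h)\ne0$ for some $\chi=(\tau_1,\dots,\tau_r;\rho)$ with $r\ge1$.

The Whittaker coefficient of a pseudo-Eisenstein series is an integral of that of its inducing data. So we may take $\rho$ to be generic, and it has a lift $\Pi_\rho$.
Next, the pairing of $\Lambda\varphi$ with a pseudo-Eisenstein series unfolds, by the Bruhat decomposition, to absolutely convergent integrals of
cuspidal components of $\varphi$ in the corresponding class. So $\varphi$ has a non-zero cuspidal component in the class $\chi$.
The spherical Hecke algebra of the Levi subgroup is finite over that of $\tilde G$. Using two places of different residual characteristics, we see that this
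component is finite under the split center of the Levi subgroup. Hence, after twisting the $\tau_i$ by powers of $\abs\det$,
\[
\Pi\simeq\Pi_\rho\boxplus\tau_1\boxplus\tau_1^\vee\boxplus\dots\boxplus\tau_r\boxplus\tau_r^\vee
\]
at almost all places. The $\Sigma_i$ are distinct and self-dual. So strong multiplicity one gives $r=1$, $\tau_1=\abs\cdot^{\pm1/2}$ and $\Pi_\rho=\Sigma$.
The constant terms of $\varphi$ have central signs $z_v$, so $z(\rho_v)=z_v$. By \eqref{eq: rho} the pair $(\Sigma,T)$ is residual, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm: global}, parts (1) and (2)}
Let $(\Sigma,T)$ be a cuspidal pair. By Lemma \ref{lem: nonzero} there is $x\in\mathcal V_T$ with $\whit^{\pn}(\FJ(x))\ne0$.
Replacing $x$ by $\frac12(x+\MM x)$ does not change $\FJ(x)$, so we may assume that $\MM x=x$.
By Lemma \ref{lem: cusp}, $\FJ(x)$ has a non-zero projection $\varphi$ to some $\tilde\pi\in\Cusp$.
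Any such $\tilde\pi$ has lift $\Pi$ and central signs $z_v$. So it is exceptional, with pair $(\Sigma,T)$.
Together with Lemma \ref{lem: inj} this proves (1). It also shows that $\tilde\pi$ is unique, so that $\varphi$ and $\FJ(x)$ have the same Whittaker function.

Write $x$ as the image of a finite sum of factorizable families $\bigotimes f_v$ with $\iota_v=z_v$. Let $\lambda\in\bigotimes_{v\in S}\sigma_v^\vee$ be the
corresponding sum of the vectors $\bigotimes\lambda^\pm(f_v)$, where the sign is $-$ exactly for $v\in T$.
On such $f_v$ only the term of \eqref{eq: degenerate} belonging to $\sigma_v$ survives. By \eqref{eq: unfold}, Lemma \ref{lem: two} and $\prod z_v=1$, we get
\[
\whit^{\pn}(\varphi,g)=2\,m^S\,2^{-\abs S}\,\Omega^\vee(g\lambda),\qquad g\in\tilde G(F_S).
\]
In particular $\tilde\pi_v\simeq\sigma_v^\vee$ for $v\in S$.

Let $\varphi^\vee\in\tilde\pi^\vee$ be unramified outside $S$, with Whittaker function $\tilde W_{\mathbf v}$ on $\tilde G(F_S)$, where $\mathbf v\in\bigotimes_{v\in S}\sigma_v$.
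For factorizable data, the Rankin--Selberg formula \cite[Theorem 6.5]{LM2} says that the pairing of $\varphi^\vee$ with the Fourier--Jacobi coefficient of $E(\varsigma;a,s,b)$ is
\[
\frac{w^SL^S(\frac12,\Pi\times\tau)}{\Delta^SL^S(1,\tau)L^S(1,\tau,\wedge^2)}\prod_{v\in S}J(\tilde W_{\mathbf v_v},f_v).
\]
Applying $\Res$ gives $(\varphi,\varphi^\vee)=l^S\langle\mathbf v,\lambda\rangle$. Hence, by \eqref{eq: jacquet},
\[
\stint_{N'(F_S)}(\tilde\pi(u)\varphi,\varphi^\vee)\pn(u)^{-1}\,du=l^S\,\Omega(\mathbf v)\Omega^\vee(\lambda).
\]
Since $\whit^{\pn^{-1}}(\varphi^\vee)=\Omega(\mathbf v)$, we conclude that $C^S(\tilde\pi)=2^{1-\abs S}m^S/l^S$. By \eqref{eq: ratio} this is \eqref{eq: main}. \qed

\section{Residual representations}\label{sec: residual}

It remains to prove part (3) of Theorem \ref{thm: global}. Write $L(s)=L^S(s,\Sigma)$, $\zeta=\zeta^S$ and $\zeta^*=\operatorname{res}_{s=1}\zeta(s)$.
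Let $\varsigma$, $\varsigma'$ be flat sections induced from $\abs\cdot^\mu\otimes\rho$ and $\abs\cdot^\mu\otimes\rho^\vee$, standard outside $S$.
Let $\varphi$, $\varphi^\vee$ be the residues of their Eisenstein series at $\mu=\frac12$.
Denote by $\Omega_S$ the Jacquet integrals over $F_S$ built from the global Whittaker functionals of $\rho$ and $\rho^\vee$, and by $M_S$ the product of the
local intertwining operators at $S$. By the unramified computations (\cite{BFH}, \cite{Sz}), the Whittaker coefficient of the Eisenstein series and the global intertwining operator are
\begin{equation}\label{eq: eis}
\frac{\zeta(\mu+\frac12)}{L(\mu+1)\zeta(2\mu+1)}\Omega_S\qquad\text{and}\qquad\frac{L(\mu)\zeta(2\mu)}{L(\mu+1)\zeta(2\mu+1)}M_S.
\end{equation}
The functional equation of the Eisenstein series then gives
\[
\Omega_S(\varsigma)=\frac{L(\mu)}{L(1-\mu)}\cdot\frac{\zeta(2\mu)}{\zeta(\mu+\frac12)}\cdot\frac{\zeta(\frac12-\mu)}{\zeta(1-2\mu)}\,\Omega_S(M_S\varsigma).
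\]
Now $L(\frac12)\ne0$, and $\zeta$ vanishes to order $\abs S-1$ at $0$. So $\Omega_S(\varsigma)=2^{-\abs S}\Omega_S(M_S\varsigma)$ at $\mu=\frac12$, and
\[
\whit^{\pn}(\varphi)\whit^{\pn^{-1}}(\varphi^\vee)=2^{-\abs S}\Big(\frac{\zeta^*}{L(\frac32)\zeta(2)}\Big)^2\Omega_S(M_S\varsigma)\Omega_S(\varsigma').
\]

By the Maass--Selberg relations, $(\varphi,\varphi^\vee)$ is the global pairing of $\varsigma'$ with the image of $\varsigma$ under the residue of the intertwining operator.
For the Tamagawa measures this pairing is $\zeta^*\zeta(2n)^{-1}$ times the pairing $\langle\cdot,\cdot\rangle_S$ given by integrating the Petersson pairing of $\rho$
over the open cell at the places of $S$. The factor $\zeta^*$ comes from $\GL_1$, and $\zeta(2n)^{-1}$ from the volumes of the maximal compact subgroups outside $S$.
By \eqref{eq: eis},
\[
(\varphi,\varphi^\vee)=\frac{(\zeta^*)^2L(\frac12)}{2\,\zeta(2n)L(\frac32)\zeta(2)}\langle M_S\varsigma,\varsigma'\rangle_S.
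\]
By \eqref{eq: jacquet}, the regularized integral of the last pairing is $C^S(\rho)^{-1}\Omega_S(M_S\varsigma)\Omega_S(\varsigma')$. Hence
\[
C^S(\tilde\pi)=\frac{2^{1-\abs S}\zeta(2n)}{L(\frac12)L(\frac32)\zeta(2)}\,C^S(\rho).
\]
By \eqref{eq: LM} and Theorem \ref{thm: local} in rank $n-1$, this is \eqref{eq: main}. The proof of Theorem \ref{thm: global} is complete. \qed

\begin{remark}\label{rem: all}
These residues exhaust the generic residual spectrum. Indeed, by \cite[Theorem 1.1]{GI} the lift of a discrete representation $\tilde\pi$ is given by an elliptic Arthur parameter
$\bigoplus_i\phi_i\boxtimes S_{d_i}$. If an unramified representation with Satake parameters $\chi_i^{\pm1}$ is generic, then by the formula of \cite{BFH} we have
$\chi_i\chi_j^{\pm1}\ne\abs\cdot^{\pm1}$ for $i\ne j$, and $\chi_i\abs\cdot^{\pm1/2}$ is not a non-trivial quadratic character.
So for generic $\tilde\pi$ the only possible summand with $d_i>1$ is $1\boxtimes S_2$. If $\tilde\pi$ is also residual, we compare its lift with its cuspidal support
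as in Lemma \ref{lem: cusp}. The support is then $\abs\cdot^{1/2}\otimes\rho$ with $\rho$ as in \eqref{eq: rho}.
\end{remark}

\end{document}
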